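# Global Hamilton–Jacobi theory with gyroscopic forces. Rigidity and applications

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when the Hamilton–Jacobi method yields all the trajectories of a mechanical system with gyroscopic forces on a closed aspherical manifold. The solutions need not be closed 1-forms. If every trajectory of a single energy level above Mañé's critical value lies on a global solution, then the manifold is a torus, the Jacobi metric is flat and the force vanishes. The proof rests on an inequality which bounds the proportion of non-minimizing trajectories from below by the size of the force. The same inequality proves Bialy's conjecture, the twisted version of the Burago–Ivanov theorem, for all metrics and dimensions at every supercritical energy. We also prove the conjecture at almost every other energy. Examples show that friction and nonholonomic constraints destroy the rigidity.

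*Keywords:* Hamilton–Jacobi equation, gyroscopic forces, magnetic flows, conjugate points, Mañé's critical value.

*MSC:* 70H20, 37J51, 53C24, 37J60.

## 1. Introduction

The Hamilton–Jacobi method replaces a mechanical system on $T^*Q$ by a vector field on $Q$. One looks for a 1-form $\alpha$ whose image is invariant, and then integrates the projected dynamics. Balseiro, Marrero, Martín de Diego and Padrón [4] derived the equation for $\alpha$ on any skew-symmetric algebroid with a 1-cocycle. Their setting covers external forces and nonholonomic constraints and, unlike that of [14], it does not require $\alpha$ to be closed. They left for future research the relation between the method and integrability. In global form, the first question is this: *for which systems does the method give every trajectory?*

For geodesic flows on a torus and closed 1-forms, the answer is a rigidity theorem. If closed solutions fill the phase space, there are no conjugate points. The metric is then flat, by the theorem of Hopf [11] in dimension two and of Burago and Ivanov [7] in every dimension. Potential forces were treated in [6]. For general convex Hamiltonians this rigidity fails, although the absence of conjugate points is still equivalent to a continuous foliation by invariant Lagrangian graphs [1].

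The next case is that of gyroscopic, or magnetic, forces. These are the linear external forces of [4] which are given by a closed 2-form $\sigma$. Bialy [5] proved that, on a conformally flat torus, a nonzero field produces conjugate points on every energy level. He conjectured that this holds for every metric. His proof and the later work [2] follow Hopf's integral method, which does not give rigidity for general metrics in dimension three or more. To our knowledge, the conjecture has remained open there.

Our goal is to answer the question above for these systems. Let $k_*$ denote Mañé's strict critical value. We obtain three results.

1. On an $n$-torus with any metric, and at any energy $k>k_*$, the proportion of non-minimizing trajectories is at least one third of the mean square norm of the best vector potential (Theorem 3.1).
2. On a closed aspherical manifold, if global solutions of the Hamilton–Jacobi equation cover one energy level $k>k_*$, then $\sigma=0$ and the Jacobi metric is that of a flat torus (Theorem 3.3). If they cover the whole phase space, the system is a free particle on a flat torus, with no assumption on $k_*$ or on the cohomology class of $\sigma$ (Corollary 3.5).
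3. Bialy's conjecture holds at every energy $k>k_*$, and at almost every energy between the maximum of the potential and $k_*$ (Theorem 3.6).

The third result falls short of the full conjecture, since a null set of energies $k\le k_*$ is not covered.

The idea of combining John's ellipsoid with the ergodic theorem is due to Burago and Ivanov [7]. With a gyroscopic force the action is not reversible, and the relevant convex body has no center of symmetry. The new point is that the barycenter condition in John's theorem then selects a primitive of $\sigma$, whose norm is a deficit in their inequality. The passage from closed minimal loops to minimizing trajectories has precedents in [12], [8] and [1], and it uses the metric description of the Aubry set in [10]. The subcritical argument adapts Struwe's monotonicity method [17], which was applied to periodic orbits below the critical value in [9] and [15].

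The paper is organized as follows. In Section 2 we describe the systems and collect the variational facts we need. Section 3 contains the three theorems. In Section 4 we test their hypotheses on rigid bodies, on systems with friction and on a nonholonomic system.

## 2. Gyroscopic forces, critical value and minimizing trajectories

Throughout the paper, $Q$ is a closed connected manifold of dimension $n\ge2$. Metrics, potentials and forces are smooth.

### 2.1. The Hamilton–Jacobi equation

Let $H=\frac12|p|_g^2+V$ be a mechanical Hamiltonian and let $F:TQ\to TQ$ be a vector bundle morphism. As shown in [4, Example 2.5], $F$ defines a skew-symmetric algebroid with a 1-cocycle on $\mathbb R\times TQ$. Its dynamics is that of $H$ under the linear external force $-F^*p$.

We call $F$ *gyroscopic* if $\sigma(v,w)=g(Fv,w)$ is a closed 2-form. In this case $H$ is conserved and the equations of motion are
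$$\nabla_{\dot\gamma}\dot\gamma=-\operatorname{grad}V+F\dot\gamma .$$
By [4, Corollary 4.1], the image of a smooth 1-form $\alpha$ is invariant if and only if
$$i_X(d\alpha-\sigma)+d(H\circ\alpha)=0,\qquad X=\alpha^\sharp. \tag{2.1}$$
The classical, or *Lagrangian*, solutions are those with $d\alpha=\sigma$ and $H\circ\alpha$ constant. We allow all the others too.

**Definition 2.1.** A *global solution* is a continuous 1-form on $Q$ whose image is invariant under the flow. The system is *HJ-complete at energy $k$* if every trajectory of energy $k$ lies in the image of a global solution.

A 1-form has only one value at each point. Therefore HJ-completeness at energy $k$ implies the following property, which is the only one we will use:

**(L)** *If a trajectory of energy $k$ returns to a point of $Q$, it does so with the same velocity.*

### 2.2. Fixing the energy

Let $k>\max V$ and let $g_k=2(k-V)g$ be the Jacobi metric. From now on, norms $|\cdot|$ and lengths $L$ refer to $g_k$. By the Maupertuis principle, the trajectories of energy $k$ are, up to parametrization, the critical curves of the action
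$$S(\gamma)=L(\gamma)-\int_\gamma\theta,$$
where $\theta$ is a local primitive of $\sigma$. We parametrize them by arc length. They define a flow on the unit tangent bundle $\Sigma$ of $g_k$, which preserves the Liouville probability measure $m$.

We denote by $\langle f\rangle$ the mean value of a function $f$ on $(Q,g_k)$. For a bounded 1-form $a$, regarded as a function on $\Sigma$,
$$\int_\Sigma a\,dm=0,\qquad \int_\Sigma a^2\,dm=\tfrac1n\langle|a|^2\rangle. \tag{2.2}$$

*Mañé's strict critical value* is
$$k_*=\inf_{d\theta=\sigma}\ \max_Q\big(\tfrac12|\theta|_g^2+V\big),$$
with $k_*=\infty$ if $\sigma$ is not exact. Note that $k_*\geq\max V$.

In the rest of this section we assume $k>k_*$. We may then fix a smooth primitive with $|\theta|\le1-\varepsilon_0$ for some $\varepsilon_0>0$, so that
$$\varepsilon_0L\le S\le2L. \tag{2.3}$$
Thus $S$ is the length functional of a Finsler metric of Randers type. On any covering of $Q$ it defines a non-symmetric distance $d$. By the Hopf–Rinow theorem, any two points are joined by a minimizer, and minimizers are trajectories.

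Let $\widehat Q$ be the covering whose deck group is the lattice $H_1(Q;\mathbb Z)/\text{torsion}$ in $H_1(Q;\mathbb R)$. A trajectory is *minimizing* if its lift to $\widehat Q$ minimizes $S$ between any two of its points. The velocities of such trajectories form a closed invariant set $\mathcal M\subset\Sigma$.

### 2.3. Subsolutions and the stable norm

Choose smooth closed forms $\omega_c$ representing the classes $c\in H^1(Q;\mathbb R)$ and depending linearly on $c$. Put
$$B=\{c:\ c([\gamma])\le S(\gamma)\ \text{ for every closed curve }\gamma\}.$$
This set is convex and compact. By (2.3), it contains $0$ in its interior.

A function $u:Q\to\mathbb R$ is a *$c$-subsolution* if, for every curve $\gamma$ from $x$ to $y$, the *defect*
$$D_{c,u}(\gamma)=S(\gamma)-\int_\gamma\omega_c-u(y)+u(x)$$
is nonnegative. We will use the following immediate facts.

- The defect is additive under concatenation. On closed curves it does not depend on $u$.
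- A curve of zero defect lifts to a minimizer in $\widehat Q$.
- Subsolutions are Lipschitz, uniformly for $c\in B$, and $|\theta+\omega_c+du|\le1$ almost everywhere.

**Lemma 2.2.** *Every $c\in B$ has a subsolution. Moreover, fix $x_0\in\widehat Q$. If $z_j$ are lattice vectors, $t_j\to\infty$ and $z_j/t_j\to w$, then*
$$\frac1{t_j}\,d(x_0,x_0+z_j)\longrightarrow\max_{c\in B}c(w).$$

*Proof.* Let $u(y)$ be the infimum of $S(\gamma)-\int_\gamma\omega_c$ over the curves in $Q$ from a fixed point to $y$. Closing these curves by arcs of bounded length shows that $u$ is finite. Concatenation shows that it is a subsolution.

The function $\ell(z)=d(x_0,x_0+z)$ is subadditive and at most $C|z|$. By Fekete's lemma, $\ell(z_j)/t_j$ converges to $N(w)$, where $N$ is a sublinear function. If $c\in B$, then $c\le\ell$, and so $c\le N$. Conversely, suppose that $c\le N$ and let $\gamma$ be a closed curve in the class $z$. Then $\ell(jz)\le jS(\gamma)+C$ for all $j\geq1$, whence $c(z)\le N(z)\le S(\gamma)$. Thus $B=\{c:c\le N\}$, and the Hahn–Banach theorem gives $N(w)=\max_{c\in B} c(w)$. ∎

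## 3. Rigidity of the Hamilton–Jacobi equation

### 3.1. The proportion of minimizing trajectories

We measure the size of an exact force by
$$\|\sigma\|_k^2=\inf_{d\eta=\sigma}\langle|\eta|^2\rangle .$$
By Hodge theory, the infimum is the same for smooth and for square integrable primitives.

We will use John's theorem [13], [3] in the following form.

> Let $B$ be a convex body in an $n$-dimensional vector space $W^*$, and let $c_0$ be the center of the ellipsoid of least volume containing $B$. Write the support function of this ellipsoid as $w\mapsto c_0(w)+\|w\|$, where $\|\cdot\|$ is a Euclidean norm on $W$. Then there are finitely many $c_i\in B$ and $\lambda_i>0$ such that
> $$\sum_i\lambda_i=n,\qquad \sum_i\lambda_i(c_i-c_0)=0,\qquad \sum_i\lambda_i\,(c_i-c_0)(w)^2=\|w\|^2. \tag{3.1}$$

**Theorem 3.1.** *Suppose that $b_1(Q)=n$ and $k>k_*$. Then*
$$m(\Sigma\setminus\mathcal M)\ \ge\ \tfrac13\,\|\sigma\|_k^2 .$$
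*If $m(\mathcal M)=1$, then $\sigma=0$ and $(Q,g_k)$ is a flat torus.*

*Proof.* Apply John's theorem to $B\subset H^1(Q;\mathbb R)$. Choose a $c_i$-subsolution $u_i$ for each $i$, and set
$$a_i=\theta+\omega_{c_i}+du_i,\qquad \eta=\frac1n\sum_i\lambda_ia_i,\qquad \beta_i=a_i-\eta .$$
Then $|a_i|\le1$ and $|\eta|\le1$ almost everywhere, and $d\eta=\sigma$ in the sense of distributions. By (3.1), the bounded closed forms $\eta-\theta$ and $\beta_i$ represent the classes $c_0$ and $c_i-c_0$, respectively. Since $\sum\lambda_i\beta_i=0$, we have almost everywhere
$$\sum_i\lambda_i|\beta_i|^2=\sum_i\lambda_i|a_i|^2-n|\eta|^2\le n\,(1-|\eta|^2). \tag{3.2}$$

Let $P$ be the orthogonal projection of $L^2(\Sigma,m)$ onto the invariant functions. By the ergodic theorem, $Pf$ is almost everywhere the time average of $f$. Define the rotation vector $R(v)\in H_1(Q;\mathbb R)$ by $c(R(v))=(P\omega_c)(v)$.

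If $u$ is Lipschitz on $Q$, then along almost every trajectory $du(\dot\gamma)$ is the derivative of the bounded function $u\circ\gamma$. Hence $P(du)=0$, and therefore
$$P\beta_i=(c_i-c_0)(R),\qquad P\eta=P\theta+c_0(R).$$
From (3.1), (2.2) and (3.2) we deduce the upper bound
$$\int_\Sigma\|R\|^2dm=\sum_i\lambda_i\int_\Sigma(P\beta_i)^2dm\le\sum_i\lambda_i\int_\Sigma\beta_i^2\,dm\le1-\langle|\eta|^2\rangle. \tag{3.3}$$

Next we bound $\|R\|$ from below on $\mathcal M$. Let $v\in\mathcal M$ be a vector for which the time averages exist, and let $\gamma$ be its trajectory. Close $\gamma|_{[0,T]}$ by an arc of bounded length. The resulting class $z_T$ satisfies $z_T/T\to R(v)$. Since $\gamma$ is minimizing,
$$T-\int_{\gamma|_{[0,T]}}\theta\le d(x_0,x_0+z_T)+C .$$
Divide by $T$ and use Lemma 2.2. As $B$ lies in its John ellipsoid,
$$1-P\theta\le\max_{c\in B}c(R)\le c_0(R)+\|R\|.$$
Thus $0\le1-P\eta\le\|R\|$ almost everywhere on $\mathcal M$, and so
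$$\|R\|^2\ge(1-P\eta)^2\ge1-2P\eta\qquad\text{on }\mathcal M. \tag{3.4}$$

Put $\delta=m(\Sigma\setminus\mathcal M)$. The set $\mathcal M$ is invariant, so (2.2) and the bound $|\eta|\le1$ give
$$\int_{\mathcal M}P\eta\,dm=\int_{\mathcal M}\eta\,dm=-\int_{\Sigma\setminus\mathcal M}\eta\,dm\le\delta .$$
Integrating (3.4) over $\mathcal M$ and comparing with (3.3), we conclude that
$$1-3\delta\le\int_\Sigma\|R\|^2dm\le1-\langle|\eta|^2\rangle .$$
This proves the inequality.

Now suppose that $\delta=0$. Then $\eta=0$, so $\sigma=0$ and the flow is the geodesic flow of $g_k$. Equality holds in (3.3), so $P\beta_i=\beta_i$ for each $i$. Moreover, (3.4) gives $\|R\|\ge1$ almost everywhere, and hence $\|R\|=1$. It follows that
$$\sum_i\lambda_i\beta_i(v)^2=1\quad\text{for almost every }v\in\Sigma,\qquad\text{that is,}\qquad \sum_i\lambda_i\,\beta_i\otimes\beta_i=g_k .$$

The invariance of $\beta_i$ under the geodesic flow says that the symmetric part of $\nabla\beta_i$ vanishes as a distribution. The skew part vanishes because $\beta_i$ is closed. So each $\beta_i$ is parallel, and in particular smooth. These forms span $T^*Q$, and a closed manifold with a parallel coframe is a flat torus. ∎

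When $V=0$, the lower bound reads $\|\sigma\|_g^2/(6k)$, where $\|\sigma\|_g$ is computed with $g$. Its constant depends neither on the metric nor on the dimension.

### 3.2. Systems which are HJ-complete

**Lemma 3.2.** *Suppose that $k>k_*$ and that (L) holds. If $z$ is a deck transformation of a covering of $Q$, then $d(x,zx)$ does not depend on $x$.*

*Proof.* We may assume $z\neq\mathrm{id}$. The function is locally Lipschitz. Let $x$ be a point where it is differentiable. Take a minimizer from $x$ to $zx$, with initial and final unit covectors $p_0$ and $p_1$.

Deform it smoothly into curves from $x'$ to $zx'$, for $x'$ near $x$. Their action is a smooth function of $x'$, which is at least $d(x',zx')$, with equality at $x$. Hence the two functions have the same differential at $x$. By the first variation formula, this differential is
$$z^*p_1-p_0-(z^*\theta-\theta). \tag{3.5}$$
Here $z^*\theta=\theta$, and $z^*p_1=p_0$ by (L). So the differential vanishes almost everywhere. ∎

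We can now state the main result on the Hamilton–Jacobi equation.

**Theorem 3.3.** *Suppose that the system is HJ-complete at one energy $k>k_*$. Then:*

*(i) The center of $\pi_1(Q)$ has finite index, and $b_1(Q)\le n$.*

*(ii) If $b_1(Q)=n$, and in particular if $Q$ is aspherical, then $\sigma=0$ and $(Q,g_k)$ is a flat torus.*

*Conversely, if $\sigma=0$ and $(Q,g_k)$ is a flat torus, the system is HJ-complete at energy $k$.*

*Proof.* The converse follows by taking the parallel unit 1-forms of $g_k$. We divide the direct statement into four steps.

*Step 1: the fundamental group.* On the universal cover, Lemma 3.2 shows that all conjugates of an element $z$ displace a given point by the same distance. The action is proper, so every conjugacy class is finite. The center is the intersection of the centralizers of finitely many generators, and hence it has finite index.

By Schur's theorem, the commutator subgroup is then finite. If $Q$ is aspherical, $\pi_1(Q)$ is torsion free, and therefore abelian. It follows that $\pi_1(Q)\cong\mathbb Z^n$ and $b_1(Q)=n$.

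From now on we assume $b=b_1(Q)\ge1$ and work on $\widehat Q$. Write $\ell_z$ for the constant value of $d(x,x+z)$. Then $B=\{c:c(z)\le\ell_z\text{ for all }z\}$.

*Step 2: if $c\in\partial B$, then $\inf_{z\ne0}(\ell_z-c(z))=0$.* Suppose that the infimum is $\delta>0$, and fix a $c$-subsolution. Cover $Q$ by $N$ sets so small that any two points of one set are joined by an arc of length at most $1$ and of defect at most $\delta/2$. Fix $\Lambda>2/\varepsilon_0$.

Consider a minimizing arc of length $N\Lambda$, and mark $N+1$ points on it at intervals $\Lambda$. Two of them project to the same set of the cover. Close the subarc between them with a short arc. The resulting loop has a nonzero class, since otherwise minimality and (2.3) would give $\varepsilon_0\Lambda\le2$. Its defect is therefore at least $\delta$.

Thus every minimizing arc of length $N\Lambda$ has defect at least $\delta/2$. A minimizer from $x$ to $x+z$, of length $L$, has defect $\ell_z-c(z)$. Hence
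$$\ell_z-c(z)\ge\max\Big\{\delta,\ \frac\delta2\Big\lfloor\frac{L}{N\Lambda}\Big\rfloor\Big\}\ge\delta'|z|$$
for all $z\ne0$ and some $\delta'>0$. This puts $c$ in the interior of $B$, which is a contradiction.

*Step 3: a map from $\partial B$ to the unit sphere $\Sigma_x$.* Fix $x\in Q$ and $c\in\partial B$. Choose $z_j\neq0$ with $\ell_{z_j}-c(z_j)\to0$. A minimizing loop at $x$ in the class $z_j$ is a periodic trajectory, by (L). Its period is bounded below independently of $j$, and its defect over one period tends to zero.

Let $v(c)\in\Sigma_x$ be a limit point of the initial velocities of these loops. The complete trajectory of $v(c)$ has zero defect on every compact interval, for *every* $c$-subsolution. In particular, $v(c)\in\mathcal M$.

For any given $c$-subsolution, $v(c)$ is the only vector of $\Sigma_x$ with this property. Indeed, the past of one such trajectory followed by the future of another has zero defect. So it is a minimizer, and it has no corner.

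The map $v:\partial B\to\Sigma_x$ is continuous. To see this, let $c_j\to c$ and take $c_j$-subsolutions $u_j$ with $u_j(x)=0$. Along a subsequence, $u_j$ converges to a $c$-subsolution $u$, and $v(c_j)$ converges to a vector whose trajectory has zero defect for $u$. By uniqueness, this vector is $v(c)$.

Finally, suppose that $c,c'\in\partial B$ lie on opposite rays from $0$. We claim that $v(c)\ne v(c')$. Otherwise one trajectory would have zero defect for both classes. It would then have zero defect for a $0$-subsolution, obtained as a convex combination of the two subsolutions. Its action would be bounded on all intervals, contrary to (2.3).

*Step 4: conclusion.* Identify $\partial B$ with $S^{b-1}$ by radial projection. Then $v:S^{b-1}\to S^{n-1}$ is a continuous map which separates antipodal points. By the Borsuk–Ulam theorem, there is no such map from $S^{b-1}$ to $\mathbb R^{b-1}$. Hence $b\le n$, and if $b=n$ the map $v$ is onto.

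In the latter case $\Sigma_x\subset\mathcal M$ for every $x$, and Theorem 3.1 applies. ∎

**Remark 3.4.** If smooth Lagrangian solutions cover a level $k>\max V$, the hypothesis $k>k_*$ is automatic. Such solutions are primitives of $\sigma$ of norm one, and over each point two of them differ. By compactness, an average of finitely many of them has norm less than one everywhere.

When the method is required to give the trajectories of all energies, no hypothesis on the critical value is needed.

**Corollary 3.5.** *Let $Q$ be aspherical and let $\sigma$ be any closed 2-form. Every trajectory lies on a global solution of the Hamilton–Jacobi equation if and only if $(Q,g)$ is a flat torus, $V$ is constant and $\sigma=0$.*

*Proof.* The conditions are clearly sufficient. To prove necessity, we first show that $\sigma$ is exact.

On the universal cover write $\sigma=d\theta$. For each deck transformation $z$, write $z^*\theta-\theta=d\psi_z$. Fix $z\ne\mathrm{id}$, a bounded connected open set $U$, and a number $\Lambda>1+\sup_Ud_g(x,zx)$. For $x\in U$, let $f_k(x)$ be the minimum of $S$ over the curves from $x$ to $zx$ whose $g$-length is at most $\Lambda$.

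These curves stay in a fixed compact set. On them, $S$ differs from $\sqrt{2k}$ times the $g$-length by a quantity that is bounded as $k\to\infty$. Hence $f_k/\sqrt{2k}\to d_g(x,zx)$. Moreover, for large $k$ the minimizers have $g$-length less than $\Lambda-\frac12$. So they are trajectories, and $f_k$ is locally Lipschitz. Formula (3.5) and property (L) give
$$f_k+\psi_z=\text{constant on }U. \tag{3.6}$$

Dividing by $\sqrt{2k}$, we see that $d_g(x,zx)$ is constant. As in Step 1 above, $\pi_1(Q)\cong\mathbb Z^n$.

Let $w$ be another deck transformation, and choose $U$ containing $x$ and $wx$. Since $w$ commutes with $z$, translating curves by $w$ gives
$$f_k(wx)-f_k(x)=\psi_w(x)-\psi_w(zx).$$
Together with (3.6), this yields
$$\psi_z(wx)-\psi_z(x)-\psi_w(zx)+\psi_w(x)=0 .$$
By Stokes' theorem, the left side is the integral of $\sigma$ over the 2-torus spanned by $z$ and $w$. These tori generate $H_2(Q)$, because $Q$ is homotopy equivalent to $\mathbb T^n$. So $\sigma$ is exact.

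Theorem 3.3 now shows that $\sigma=0$ and that $g_k$ is flat for all large $k$. By the maximum principle, two conformal flat metrics on a closed manifold differ by a constant factor. Hence $V$ is constant and $g$ is flat. ∎

### 3.3. Conjugate points

Let $Q=\mathbb T^n$, with an arbitrary metric, and let $k>\max V$. Fix a primitive $\theta$ of $\sigma$ on the universal cover $\mathbb R^n$. For $x\in\mathbb R^n$ define
$$\mathrm{Exp}_x:T_x\mathbb R^n\to\mathbb R^n,\qquad \mathrm{Exp}_x(r\xi)=\gamma_\xi(r)\quad(r\ge0,\ |\xi|=1),$$
where $\gamma_\xi$ is the trajectory with initial velocity $\xi$. This map is $C^1$, and it is smooth away from $0$. The level $k$ has *no conjugate points* if every $\mathrm{Exp}_x$ is a local diffeomorphism.

Put $U(r\xi)=S(\gamma_\xi|_{[0,r]})$. Away from $0$, the first variation formula gives $dU=\mathrm{Exp}_x^*(\dot\gamma_\xi^\flat-\theta)$. Hence, for any absolutely continuous path $\zeta:[0,1]\to T_x\mathbb R^n$,
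$$U(\zeta(1))-U(\zeta(0))\le S(\mathrm{Exp}_x\circ\zeta). \tag{3.7}$$
If there are no conjugate points and $\zeta$ avoids $0$, equality holds only when $\zeta$ moves outwards along a ray.

**Theorem 3.6.** *Consider a mechanical system with a gyroscopic force on $\mathbb T^n$.*

*(i) If a level $k>k_*$ has no conjugate points, then $\sigma=0$ and $g_k$ is flat.*

*(ii) Almost every level $k\in(\max V,k_*)$ has conjugate points.*

*In particular, a nonzero gyroscopic force produces conjugate points at every energy above $k_*$, and at almost every energy above $\max V$.*

*Proof of (i).* Take the periodic primitive $\theta$ of Section 2.2, so that $U(r\xi)\ge\varepsilon_0r$. By (3.7), a partial lift under $\mathrm{Exp}_x$ of a path of finite length stays in a compact set. So such paths can be lifted completely. Thus $\mathrm{Exp}_x$ is a covering of $\mathbb R^n$, and hence a diffeomorphism. Now (3.7) says that every trajectory is minimizing, and Theorem 3.1 applies. ∎

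*Proof of (ii).* Fix $\max V<k_0<k_1<k_*$. It is enough to treat almost every $k\in(k_0,k_1)$.

*Step 1: a closed curve of negative action* (compare [16]). Suppose that every closed curve in $\mathbb R^n$ has nonnegative action at energy $k_1$. Then the infimum $u(y)$ of the action from a fixed point to $y$ is finite and locally Lipschitz. The form $a=\theta+du$ satisfies $|a|\le1$ and $da=\sigma$.

Average the integer translates of $a$ over large cubes. A weak-$*$ limit is a periodic form with the same two properties. So $\sigma$ is exact on $\mathbb T^n$, and this limit is a smooth primitive plus the differential of a Lipschitz function. Mollifying that function gives $k_*\le k_1$, a contradiction. Hence there is a closed curve of negative action at energy $k_1$.

*Step 2: a mountain pass.* For $x\ne y$, let $\mathcal H$ be the affine Hilbert space of $H^1$ paths $[0,1]\to\mathbb R^n$ from $x$ to $y$. Define
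$$\mathcal L_k(\gamma)=\Big(\int_0^1|\dot\gamma|_{g_k}^2dt\Big)^{1/2},\qquad \mathcal E_k(\gamma)=\mathcal L_k(\gamma)-\int_\gamma\theta .$$
We have $\mathcal E_k\ge S$, with equality exactly for paths of constant speed. The functional $\mathcal E_k$ is smooth, and its gradient is bounded and Lipschitz on bounded sets. Its critical points are the trajectories of energy $k$ from $x$ to $y$, run at constant speed.

Every bounded sequence $\gamma_j$ with $d\mathcal E_k(\gamma_j)\to0$ has a convergent subsequence. Indeed, a subsequence converges weakly and uniformly to some $\gamma$. Evaluating $d\mathcal E_k(\gamma_j)$ on $\gamma_j-\gamma$ gives $\int g_k(\dot\gamma_j,\dot\gamma_j-\dot\gamma)\,dt\to0$, and this implies strong convergence.

Subtract a constant form from $\theta$ so that it vanishes at $x$. Choose $\rho>0$ such that $|\theta|_{g_{k_0}}\le\frac12$ on the $g_{k_0}$-ball of radius $\rho$ about $x$. Then, for $k\ge k_0$,
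$$\mathcal E_k\ge\tfrac12\mathcal L_{k_0}\qquad\text{whenever }\mathcal L_{k_0}\le\rho .$$

Take $y$ so close to $x$ that the straight segment $\gamma_0$ satisfies $\mathcal L_{k_1}(\gamma_0)<\rho/4$. By iterating the curve of Step 1 we find $\gamma_1\in\mathcal H$ with $\mathcal E_{k_1}(\gamma_1)<0$. Necessarily $\mathcal L_{k_0}(\gamma_1)>\rho$. Set
$$\mu(k)=\inf_h\ \max_{s\in[0,1]}\mathcal E_k(h(s)),$$
where $h$ runs over the continuous paths in $\mathcal H$ from $\gamma_0$ to $\gamma_1$. For $k\in[k_0,k_1]$ we have
$$\mu(k)\ge\rho/2>\max\{\mathcal E_k(\gamma_0),\mathcal E_k(\gamma_1)\}.$$

The function $\mu$ is nondecreasing, so it is differentiable almost everywhere. Fix a point $k\in(k_0,k_1)$ of differentiability, and drop the index $k$. There is $a>0$ such that $\mathcal L_{k+\delta}\ge(1+a\delta)\mathcal L$ for small $\delta>0$. Choosing almost optimal paths at energy $k+\delta$, we obtain a constant $M\ge1$ and, for each small $\delta$, a path $h_\delta$ on which
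$$\mathcal E+a\delta\mathcal L\le\mu+M\delta .$$
In particular, with $\Lambda=(M+1)/a$,
$$\mathcal E\le\mu+M\delta\ \text{ on }h_\delta,\qquad \mathcal L\le\Lambda\ \text{ at the points of $h_\delta$ where }\mathcal E\ge\mu-\delta. \tag{3.8}$$

*Step 3: the critical points.* Assume that the level $k$ has no conjugate points, and let $\gamma$ be a critical point of $\mathcal E$. Extend this trajectory backwards to a point $x'$. Every path of $\mathcal H$ that is uniformly close to $\gamma$ lifts under $\mathrm{Exp}_{x'}$ to a path which avoids $0$ and has the same endpoints as the lift of $\gamma$. By (3.7) and its equality case, $\gamma$ is the strict minimum of $\mathcal E$ on a small closed ball $\overline O\subset\mathcal H$ centered at $\gamma$.

Moreover, $\inf_{\partial O}\mathcal E>\mathcal E(\gamma)$. Otherwise, take $\gamma_j\in\partial O$ with $\mathcal E(\gamma_j)\to\mathcal E(\gamma)$. By weak lower semicontinuity, a subsequence converges weakly to $\gamma$. Then $\mathcal L(\gamma_j)\to\mathcal L(\gamma)$, so the convergence is strong, which is impossible on $\partial O$.

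The critical points with $\mathcal E=\mu$ and $\mathcal L\le\Lambda+1$ form a compact set of strict local minima of the same value. Hence this set is finite, and possibly empty. Let $O_1,\dots,O_r$ be the corresponding open balls. By the compactness property of Step 2, there is $\kappa>0$ such that $\mathcal E\ge\mu+\kappa$ on each $\partial O_i$, and
$$\|d\mathcal E\|\ge\kappa\quad\text{on}\quad\{|\mathcal E-\mu|\le\kappa,\ \mathcal L\le\Lambda+1\}\setminus\textstyle\bigcup_iO_i. \tag{3.9}$$

*Step 4: the deformation.* Take $\delta$ small, with $M\delta<\kappa$. The path $h_\delta$ starts outside the balls $O_i$, because $\mathcal E(\gamma_0)<\mu$. By (3.8) it cannot cross their boundaries. Neither can the negative gradient lines that start on it.

Let $\chi:\mathbb R\to[0,1]$ be continuous, equal to $0$ below $\mu-\delta$ and equal to $1$ above $\mu-\delta/2$. Move each point $h_\delta(s)$ along the negative gradient flow for the time
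$$2M\delta\,\kappa^{-2}\,\chi\big(\mathcal E(h_\delta(s))\big).$$
For small $\delta$ the endpoints stay fixed. By (3.8), the points that move remain in $\{\mathcal L\le\Lambda+1\}$.

Suppose that a point ends at a value above $\mu-\delta/2$. Then it has moved for the full time within the region of (3.9), and so it has descended by at least $2M\delta$. This contradicts (3.8). Therefore the deformed path lies in $\{\mathcal E\le\mu-\delta/2\}$, contrary to the definition of $\mu$.

So the level $k$ has conjugate points. ∎

**Remark 3.7.** In Finsler terms, part (i) says that a Randers metric on $\mathbb T^n$ without conjugate points is the sum of a flat Riemannian norm and a closed 1-form.

## 4. Examples

The following examples show that the hypotheses of Section 3 cannot simply be dropped. All of them belong to the framework of [4].

### 4.1. Rigid bodies

**Example 4.1.** Let $Q$ be a compact connected Lie group with a left-invariant metric, and let $V=0$ and $\sigma=0$. By conservation of the spatial momentum, every right-invariant 1-form solves (2.1). These forms cover $T^*Q$, so the system is HJ-complete at all energies. If the group is not abelian, most of them are not closed.

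The free rigid body on $SO(3)$ thus shows that part (ii) of Theorem 3.3 needs a topological hypothesis. It also shows that Definition 2.1 is strictly weaker than its Lagrangian version.

### 4.2. Linear external forces which are not gyroscopic

**Example 4.2.** On the flat torus, take any smooth map $W:\mathbb T^n\to\mathbb R^n$ and the force given by $F^*=DW$. The equation of motion is
$$\ddot q=-DW(q)\,\dot q .$$
The vector $\dot q+W(q)$ is conserved. Therefore the forms $\alpha_\lambda=\lambda-W$, with $\lambda\in\mathbb R^n$, are global solutions which foliate $T^*\mathbb T^n$.

The projected dynamics of $\alpha_0$ is $\dot q=-W(q)$, an arbitrary flow on the torus. So, once the force may do work, a complete family of solutions puts no restriction on the reduced dynamics. In agreement with Corollary 3.5, such a force is gyroscopic only if $W$ is a Killing field, that is, a constant.

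### 4.3. A nonholonomic system

**Example 4.3.** On $\mathbb T^3\times\mathbb R$, with coordinates $(x,y,z,w)$, consider the Lagrangian and the constraint
$$\tfrac12\big(\dot x^2+\dot y^2+(\dot z-\dot w)^2+(\dot w-f(x)\dot y)^2\big),\qquad \dot w=f(x)\dot y,$$
where $f$ is periodic and not constant. The constraint distribution has the orthonormal frame
$$e_1=\partial_x,\qquad e_2=\partial_y+f(x)(\partial_z+\partial_w),\qquad e_3=\partial_z .$$
Its orthogonal complement is spanned by $\partial_z+\partial_w$. The only nonzero bracket is $[e_1,e_2]=f'(x)(\partial_z+\partial_w)$, so all the projected brackets vanish.

Reduction by the translations in $w$ gives a skew-symmetric algebroid on $T\mathbb T^3$. Its Hamilton equations are
$$\dot x=p_1,\qquad\dot y=p_2,\qquad\dot z=p_3+f(x)p_2,\qquad\dot p_1=\dot p_2=\dot p_3=0 .$$
The sections on which $p_1,p_2,p_3$ are constant are cocycles. They solve the Hamilton–Jacobi equation and foliate the phase space. The flow preserves the standard volume. There are no conjugate points, since on the universal cover the time-one map
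$$p\longmapsto\Big(x+p_1,\ y+p_2,\ z+p_3+p_2\int_0^1f(x+sp_1)\,ds\Big)$$
is a diffeomorphism.

Nevertheless, the reduced metric $dx^2+dy^2+(dz-f\,dy)^2$ is not flat: its scalar curvature is $-\frac12(f')^2$. Thus neither Theorem 3.3 nor Theorem 3.6 extends to nonholonomic systems, even those with an invariant measure.

## 5. Conclusions and future work

On a closed aspherical manifold, the Hamilton–Jacobi method gives all the trajectories of a system with potential and gyroscopic forces only for the free particle on a flat torus. Allowing non-closed solutions does not change this. Above the critical value, one energy level is enough to force rigidity, and Theorem 3.1 measures the set of trajectories that no Lagrangian solution can reach.

Three questions remain. The first is Bialy's conjecture on the null set of energies $k\le k_*$ left out by Theorem 3.6. There the length of a trajectory is no longer controlled by its action, and our mountain pass may escape to infinity. The second is whether a nontrivial system on a torus can be HJ-complete at a single subcritical energy, necessarily with non-Lagrangian solutions. The third is to classify the HJ-complete systems on manifolds which are not aspherical, where Example 4.1 suggests a close relation with Lie groups.
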